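# CRITICAL ONE-ARM PROBABILITY FOR THE METRIC GAUSSIAN FREE FIELD IN ALL DIMENSIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sign clusters of the Gaussian free field on the metric graph of a transient weighted graph with volume growth exponent $\alpha$ and Green's function exponent $\nu$. We find the order of the critical one-arm probability at distance $R$ for all values of these exponents. It is $R^{-\nu/2}$ if $3\nu<2\alpha$, it is $R^{-\nu/2}\sqrt{\log R}$ if $3\nu=2\alpha$, and it is $R^{\nu-\alpha}$ if $3\nu>2\alpha$. On $\mathbb Z^\alpha$ with $\alpha\ge6$ we obtain exact asymptotics. For Euclidean balls in $\mathbb Z^6$, the one-arm probability is asymptotic to $6\pi^{-2}g(0,0)^{-1/2}R^{-2}\sqrt{\log R}$, where $g$ is the Green's function.

## 1. Introduction

Percolation of the excursion sets of the Gaussian free field on a metric graph goes back to Lupu [Lu]. Although the model has long-range correlations, its critical two-point function and the law of its cluster capacity are known exactly [Lu, DPR2, DPR3]. No such formula is available for the radius of a cluster, whose tail is the subject of this article.

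Let $\mathcal G=(G,\lambda)$ be a connected, locally finite, transient weighted graph, and let $\lambda_x=\sum_y\lambda_{x,y}$. The Green's function $g$ is the inverse of $Lf(x)=\sum_y\lambda_{x,y}(f(x)-f(y))$. The metric graph $\widetilde{\mathcal G}$ has an interval of length $1/(2\lambda_{x,y})$ for each edge. It carries a diffusion $X$, whose Green's function extends $g$, and a continuous centered Gaussian field $\varphi$ with covariance $g$.

Given a metric $d$ on $G$, the ball $B(x,r)$ consists of the vertices within distance $r$ of $x$ and the edges between them. Its boundary $\partial B(x,r)$ is the set of its vertices that have a neighbor outside. We fix $0\in G$ and study
$$\psi(R)\overset{\rm def.}{=}\mathbb P\big(0\text{ is connected to }\partial B(0,R)\text{ in }\{\varphi\ge0\}\big).$$
Our assumptions are those of [DPR5]: for some $0<\nu\le\alpha-2$,
$$\lambda_{x,y}/\lambda_x\ge c\quad\text{for all neighbors }x,y,\tag{$p_0$}$$
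$$cr^\alpha\le\lambda(B(x,r))\le Cr^\alpha\quad\text{for all }x\in G,\ r\ge1,\tag{$V_\alpha$}$$
$$c\le g(x,x)\le C,\qquad c\,d(x,y)^{-\nu}\le g(x,y)\le C\,d(x,y)^{-\nu}\quad\text{for all }x\ne y\in G.\tag{$G_\nu$}$$

**Theorem 1.1.** *Under $(p_0)$, $(V_\alpha)$ and $(G_\nu)$, one has $c\,\theta(R)\le\psi(R)\le C\,\theta(R)$ for all $R\ge2$, where*
$$\theta(R)\overset{\rm def.}{=}\begin{cases}R^{-\nu/2}&\text{if }3\nu<2\alpha,\\ R^{-\nu/2}\sqrt{\log R}&\text{if }3\nu=2\alpha,\\ R^{\nu-\alpha}&\text{if }3\nu>2\alpha.\end{cases}$$

Drewitz, Prévost and Rodriguez [DPR5] proved this for $\nu<\alpha/2$, following [DW, DPR3, DPR4]. At $\nu=\alpha/2$ it was known up to a power of $\log R$ [DPR4]. On $\mathbb Z^\alpha$ it is due to Cai and Ding [CD1, CD2] for $\alpha\ne6$ and to Gao [Ga] for $\alpha=6$. Rodriguez, Shi and Zhang [RSZ] proved it on general graphs for $3\nu>2\alpha$. For $3\nu=2\alpha$ their bounds differ by a factor $\log R$, and they announce forthcoming work on the sharp order.

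The new part of Theorem 1.1 is thus the range $\alpha/2\le\nu\le2\alpha/3$ on general graphs, which includes all Cayley graphs of growth degree $4$, $5$ or $6$. In particular, the estimate of [DPR5] holds if and only if $\nu<2\alpha/3$.

On the lattice we go beyond the order of magnitude. Let $\mathsf D$ be the open unit ball of a norm on $\mathbb R^\alpha$. Let $v$ be a positive solution of
$$\Delta v=v^2\ \text{ in }\mathsf D,\qquad v\to\infty\ \text{ at }\partial\mathsf D.$$
Such a solution exists [Ke], and it describes the range of super-Brownian motion [LG].

**Theorem 1.2.** *Let $\mathcal G=\mathbb Z^\alpha$ with unit weights, $\alpha\ge6$, and let $d$ be given by the norm with unit ball $\mathsf D$. Then, as $R\to\infty$,*
$$\psi(R)\sim\sqrt{\frac{2}{\pi g(0,0)}}\;\frac{v(0)}{\gamma_R R^2}.$$
*Here $\gamma_R=(32\pi^3/\log R)^{1/2}$ if $\alpha=6$, and $\gamma_R$ is a constant in $(0,\infty)$ depending only on $\alpha$ if $\alpha>6$.*

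For the Euclidean ball in dimension six, $v(x)=24(1-|x|^2)^{-2}$, and so
$$\psi(R)\sim\frac{6}{\pi^2\sqrt{g(0,0)}}\,\frac{\sqrt{\log R}}{R^2}.$$
To our knowledge, only bounds up to constants were available for $\alpha\ge6$. Exact asymptotics for Bernoulli percolation in high dimensions appear in [BH, CCFK]. We do not treat exact asymptotics for $\alpha\in\{3,4,5\}$. There Cai and Ding [CD3] obtain them for the cluster diameter, and note that their proof adapts to $\psi$.

Both proofs use the incipient infinite cluster, which Werner [We] described by adding an independent diffusion to the field. We show that it dominates the cluster conditioned on the one-arm event, using the exploration of negative clusters from [CD2]. An energy estimate shows that its capacity is rarely small, and a recursion in the spirit of [KN] then gives Theorem 1.1. For $3\nu\ne2\alpha$ this takes only Sections 2 and 3.

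Section 4 treats $3\nu=2\alpha$. It extends to general graphs the bound on a weighted escape probability that Gao [Ga] proved on $\mathbb Z^6$. Our argument combines a last-exit identity with concentration of a potential, an idea from Lawler's work on four-dimensional random walks [La]. In Section 5 we prove a law of large numbers relating capacity and volume, and deduce Theorem 1.2 by a Cameron–Martin shift. No earlier one-arm estimate is used.

## 2. A three-point inequality

This section collects the formulas on which the proofs rest, ending with Proposition 2.3. We write $\beta=\alpha-\nu$. Constants $c,C$ depend only on those in the three assumptions, unless indicated otherwise.

By [DPR1, (2.8), (2.10), (3.11)], neighbors satisfy $d(x,y)\le C$ and $c\le\lambda_{x,y}\le\lambda_x\le C$, and $\operatorname{cap}(B(x,r))\le Cr^\nu$ for $r\ge1$. Balls of radius $r$ therefore contain of order $r^\alpha$ vertices. We estimate sums of powers of $g$ over dyadic shells without further comment.

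Let $P_x$ be the law of $X$, let $H_K$ be the hitting time of $K$, and let $g_K$ be the Green's function killed on $K$. The local times $\ell_y(t)$ are normalized by $E_x[\ell_y(\infty)]=g(x,y)$. Sums over subsets of $\widetilde{\mathcal G}$ run over their vertices. We write $\langle f,f'\rangle=\sum_Gff'$ and $gf=\sum_yg(\cdot,y)f(y)$.

For a compact set $K$ with finitely many components, $e_K$ is its equilibrium measure, of total mass $\operatorname{cap}(K)$. Put $\bar e_K=e_{K\cap G}$. Then $\bar e_K(x)\le\lambda_x$, and $\bar e_K(x)$ is non-increasing in $K\ni x$. If $K$ is connected and contains a vertex, each of its points lies on an edge with an endpoint in $K$. With $C_1^{-1}=\inf_{y\sim z}P_y(H_z<\infty)$, this gives
$$P_x(H_K<\infty)\le C_1\,g\bar e_K(x),\qquad \operatorname{cap}(K)\le C_1\langle 1,\bar e_K\rangle.\tag{2.1}$$

By $(G_\nu)$ we can fix $C_0\ge4$ such that, for $r\ge1$ and $s\ge C_0r$,
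$$P_y(H_{B(x,r)}=\infty)\ge\tfrac12\ \text{ for }y\in\partial B(x,s),\qquad g_{\partial B(x,s)}(y,z)\ge cr^{-\nu}\ \text{ for }y,z\in B(x,r).\tag{2.2}$$
Let $T_x(r)=\langle1,\ell(H_{\partial B(x,r)})\rangle$. Kac's moment formula gives $E_x[T_x(r)^k]\le k!(Cr^\beta)^k$, and (2.2) gives $E_x[T_x(r)]\ge cr^\beta$ for $r\ge C$. Apply the Paley–Zygmund inequality in the ball of radius $2^{k-2}$ around the point where $X$ hits $\partial B(x,2^{k-1})$. For $k\ge C$ we get
$$P_x\big(T_x(2^k)\ge c_12^{k\beta}\,\big|\,X_t,\ t\le H_{\partial B(x,2^{k-1})}\big)\ge c.\tag{2.3}$$

Suppose that $K$ lies in a ball $D$ and does not meet $\partial D$. Let $\sigma_p(y)$ be the effective conductance between $p\in\partial K$ and $y\in\partial D$, that is, the mass of excursions from $p$ to $y$ avoiding $K\cup\partial D$. Reversibility and the Markov property give, for $z\notin D$,
$$P_z(X_{H_K}=p)=\sum_{y\in\partial D}\sigma_p(y)g_K(y,z),\qquad e_K(p)=\sum_{y\in\partial D}\sigma_p(y)P_y(H_K=\infty).\tag{2.4}$$

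We turn to clusters. For a continuous $m\ge0$ on $\widetilde{\mathcal G}$, let $\mathcal C_x$ be the closure of the component of $x$ in $\{m>0\}$. Define $\mathcal C_x^B$ in the same way from $\{m>0\}\cap B$, and put $\mathcal C_x^r=\mathcal C_x^{B(x,r)}$. We write $x\leftrightarrow A$ if $\mathcal C_x$ meets $A$. We set $m_K=m1_K$ and call $m(K)=\langle1,m_K\rangle$ the mass of $K$.

Under $\mathbb P$ we take $m=|\varphi|$. All clusters are then bounded [DPR2], and $2\psi(R)=\mathbb P(0\leftrightarrow\partial B(0,R))$. For open $A$, let $\varphi^A$ be the field with covariance $g_{A^c}$. We use three facts from [Lu], the last of which follows from the loop soup representation.

1. Given $m$, the signs of $\varphi$ on the clusters are independent and uniform.
2. Let $K$ be an explored set, such as $\mathcal C_x$ or $\mathcal C_x^B$. Given $K$ and $\varphi|_K$, the field off $K$ is the harmonic extension of $\varphi|_K$ plus a copy of $\varphi^{K^c}$.
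3. If $A_1,\dots,A_k$ are disjoint open subsets of $A$, independent fields $\varphi^{A_j}$ can be coupled with $\varphi^A$ so that $|\varphi^{A_j}|\le|\varphi^A|$ for all $j$.

We work with the finite measure $\mathbb M_x[\,\cdot\,]=\mathbb E[m_x\,\cdot\,]$, under which $\mathcal C$ stands for $\mathcal C_x$. By fact 1,
$$\mathbb M_x[m_{\mathcal C}(y)]=g(x,y),\qquad\mathbb M_x[y\in\mathcal C]=\mathbb E[\varphi_x\operatorname{sgn}\varphi_y]\le Cg(x,y).\tag{2.5}$$
Call $Z\ge0$ increasing if it is a non-decreasing function of $m_{\mathcal C_x}$. Then $\mathbb E[Z\mid\varphi_x=s]$ is non-decreasing in $s>0$. Splitting according to whether $m_x\le\delta$, we obtain
$$\mathbb E[Z']\le\delta^{-1}\mathbb M_x[Z']+C\delta\,\mathbb M_x[Z]\qquad\text{whenever }0\le Z'\le Z,\ 0<\delta\le1.\tag{2.6}$$

Let $\widehat{\mathbb P}_x=\mathbb P\otimes P_x$ and $m^t=(\varphi^2+2\ell(t))^{1/2}$. Dynkin's isomorphism [MR, Chapter 8], combined with fact 1, states that for $f,F\ge0$,
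$$\mathbb M_x\big[\langle f,m_{\mathcal C}\rangle F(m)\big]=\widehat{\mathbb E}_x\Big[\int_0^\infty F(m^t)\,\mathrm d\langle f,\ell(t)\rangle\Big].\tag{2.7}$$
It also holds for $\varphi^A$ and the diffusion killed outside $A$. The set $\{\ell(t)>0\}$ is connected and dense in $X_{[0,t]}$. Under $\widehat{\mathbb P}_x$ we take $m=m^\infty$, so that $\mathcal C_x$ is the incipient infinite cluster; compare [We].

**Lemma 2.1.** *Let $B\ni x$ be a ball and let $F\ge0$ be a function of $m|_B$. Then*
$$\widehat{\mathbb E}_x[F/m_x]=\sum_pe_B(p)\,\mathbb E[m_pF;\,p\leftrightarrow x].\tag{2.8}$$
*For square-integrable $F$ this equals $\mathbb E[\operatorname{sgn}(\varphi_x)\langle e_B,\varphi\rangle F]$. If $B=B(x,r)$ with $r\ge1$ and $d(x,z)\ge2C_0r$, then*
$$\mathbb M_z[F;\,x\in\mathcal C]\le\Gamma g(x,z)\,\widehat{\mathbb E}_x[F/m_x]\tag{2.9}$$
*with $\Gamma=C$. On $\mathbb Z^\alpha$, and on its subdivisions used in Section 5, one can take $\Gamma\to1$ as $d(x,z)/r\to\infty$.*

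*Proof.* Take $f=e_B$ in (2.7). By the last-exit decomposition, the integral evaluates the integrand at the last visit of $X$ to $B$, in expectation. At that time $m^t=m^\infty$ on $B$. This proves (2.8), and its second form follows from fact 1.

For bounded $F$, conditioning on $\varphi|_B$ gives
$$\mathbb M_z[F;\,x\in\mathcal C]=\mathbb E[\varphi_z\operatorname{sgn}(\varphi_x)F]=\sum_pP_z(X_{H_B}=p)\,\mathbb E[m_pF;\,p\leftrightarrow x].$$
By (2.4), $P_z(X_{H_B}=p)$ is at most $e_B(p)\max_{\partial D}g(\cdot,z)/\min_{\partial D}P_\cdot(H_B=\infty)$. Take $D=B(x,C_0r)$ in general, and $D=B(x,\sqrt{r\,d(x,z)})$ on the lattice. ∎

For a summable $f$ on $G$ and $h=gf$, define $Q_h(K)=\langle f,(g-g_K)f\rangle$. This is the least Dirichlet energy of a function that equals $h$ on $K$ and vanishes at infinity. It increases with $K$, and it equals $\operatorname{cap}(K)$ if $h=1$ on $K$. The Cauchy–Schwarz inequality for the kernel $g-g_K$ gives
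$$\langle h,\rho\rangle^2\le Q_h(K)\,\langle\rho,g\rho\rangle\qquad\text{for }\rho\text{ supported on }K.\tag{2.10}$$
The next lemma contains weighted forms of the capacity tail of [DPR2, DPR3] and of the tail bound in [DPR5, Proposition 2.1].

**Lemma 2.2.** *Let $F\ge0$ be a function of $\varphi1_{\mathcal C_x}$ that vanishes when $\varphi_x\le0$. Then*
$$\mathbb E[F(\varphi-h)]=\mathbb E\big[F(\varphi)\exp\big(-\langle f,m_{\mathcal C_x}\rangle-\tfrac12Q_h(\mathcal C_x)\big)\big].\tag{2.11}$$
*If $f\ge0$ and $t>0$, then*
$$\mathbb M_x[Q_h(\mathcal C)\wedge t]\le Ch(x)\sqrt t,\qquad\mathbb M_x[\operatorname{cap}(\mathcal C)\wedge t]\le C\sqrt t.\tag{2.12}$$
*Moreover, $\mathbb E[(m_x\wedge1)(\operatorname{cap}(\mathcal C_x)\wedge t)]\ge c\sqrt t$ for $t\ge1$.*

*Proof.* The law of $\varphi-h$ has density $\exp(-\langle f,\varphi\rangle-\frac12\langle f,gf\rangle)$. Given $\varphi1_{\mathcal C_x}$, with $\varphi_x>0$, the variable $\langle f,\varphi\rangle$ is Gaussian with mean $\langle f,m_{\mathcal C_x}\rangle$ and variance $\langle f,g_{\mathcal C_x}f\rangle$. This gives (2.11).

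Apply (2.11) to $F=\varphi_x^+$ and $t^{-1/2}h$. If $f\ge0$, we get
$$\mathbb M_x\big[1-e^{-Q_h(\mathcal C)/2t}\big]\le2\,\mathbb E\big[\varphi_x^+-(\varphi_x-t^{-1/2}h(x))^+\big]\le t^{-1/2}h(x),$$
which is the first bound. Next take $f=t^{-1/2}e_B$ and let $B$ exhaust the graph. By dominated convergence,
$$\mathbb E[F(\varphi_x-t^{-1/2})]=\mathbb E\big[F(\varphi_x)e^{-\operatorname{cap}(\mathcal C_x)/2t}\big]$$
for $F(s)=s^+$ and for $F(s)=s^+\wedge1$. These two choices give the remaining bounds. ∎

Let $\tau(x,y,z)=\mathbb M_z[m_{\mathcal C}(x)m_{\mathcal C}(y)]$, which is symmetric in its arguments. The second inequality below is an analogue of Gladkov's inequality for Bernoulli percolation [Gl].

**Proposition 2.3.** *For all $x,y,z\in G$,*
$$\tau(x,y,z)\le\mathbb M_z[(g-g_{\mathcal C})(x,y)]+Cg(x,z)g(y,z)\le C\sqrt{g(x,y)g(y,z)g(z,x)}.\tag{2.13}$$

*Proof.* Conditioning on $\varphi_z$ shows that
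$$\mathbb M_z[\varphi_x\varphi_y]=\mathbb M_z[g(x,y)]+\sqrt{2/(\pi g(z,z))}\;g(x,z)g(y,z).$$
Conditioning on $\varphi1_{\mathcal C_z}$ shows that the same quantity equals $\tau(x,y,z)+\mathbb M_z[g_{\mathcal C}(x,y)]$. This gives the first inequality.

Let $f=s1_{\{x\}}+s^{-1}1_{\{y\}}$ with $s^2=g(y,z)/g(x,z)$. Then $h(z)=2\sqrt{g(x,z)g(y,z)}$ and $(g-g_{\mathcal C})(x,y)\le Q_h(\mathcal C)\wedge g(x,y)$. The second inequality follows from (2.12) and from $g(x,z)g(z,y)\le g(z,z)g(x,y)$. ∎

## 3. Proof of Theorem 1.1

The function $\theta$ enters through two moment bounds.

**Proposition 3.1.** *For $x\in G$, $r\ge2$ and $B=B(x,r)$,*
$$\mathbb M_x[\operatorname{cap}(\mathcal C);\,\mathcal C\subset B]\le C/\theta(r),\tag{3.1}$$
$$\sum_{y,z\in B}g(y,z)\tau(x,y,z)\le Cr^{2\beta}\theta(r).\tag{3.2}$$

*Proof when $3\nu\ne2\alpha$.* The left side of (3.1) is at most $Cr^{\nu/2}$ by (2.12), and at most $Cr^\beta$ by (2.1) and (2.5). By (2.13), the left side of (3.2) is at most
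$$C\sum_{y,z\in B}g(y,z)^{3/2}\big(g(x,y)+g(x,z)\big)\le Cr^\beta\big(1\vee r^{\alpha-3\nu/2}\big)=Cr^{2\beta}\theta(r).\qquad∎$$

The case $3\nu=2\alpha$ is proved in Section 4. We need two further lemmas. Let $\Psi(r)=\sup_x\mathbb M_x[x\leftrightarrow\partial B(x,r)]$, which is bounded and non-increasing, and let
$$\mathsf S_{x,r,\delta}=\big\{\operatorname{cap}(\mathcal C_x^r)\le\delta\,\theta(r)^{-2}\big\}\cup\big\{m(\mathcal C_x^r)\le\delta r^\beta/\theta(r)\big\}.$$

**Lemma 3.2.** $\displaystyle\lim_{\delta\to0}\limsup_{r\to\infty}\sup_x\widehat{\mathbb P}_x(\mathsf S_{x,r,\delta})=0$.

**Lemma 3.3.** *Let $\eta=C_0$, or let $\eta>0$ be arbitrary in the setting of Theorem 1.2. For $r\ge C(\eta)$ and every event $\mathsf E$ determined by $m1_{\mathcal C_x^r}$,*
$$\mathbb M_x\big[\mathsf E,\ x\leftrightarrow\partial B(x,(1+3\eta)r)\big]\le C(\eta)\big(\Psi(\eta r/2)+r^{-\nu/2}\big)\,\widehat{\mathbb P}_x(\mathsf E).$$

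*Proof of Theorem 1.1.* The lower bound follows from the capacity tail, as in [Ga, RSZ]. For $t\ge1$, Lemma 2.2 and (3.1) give
$$c\sqrt t\le\mathbb E[(m_0\wedge1)(\operatorname{cap}(\mathcal C_0)\wedge t)]\le C/\theta(R)+2t\,\psi(R).$$
Take $\sqrt t$ to be a large multiple of $1/\theta(R)$.

For the upper bound, let $\varepsilon>0$. Choose $\delta$ so that $\widehat{\mathbb P}_x(\mathsf S_{x,r,\delta})\le\varepsilon$ for all $x$ and all large $r$. By (2.12), the complement of $\mathsf S_{x,r,\delta}$ has $\mathbb M_x$-measure at most $C\delta^{-1/2}\theta(r)$. Since $r^{-\nu/2}\le C\theta(r)$, Lemma 3.3 yields, for large $r$,
$$\Psi((1+3C_0)r)\le C(\varepsilon)\theta(r)+C\varepsilon\Psi(r).$$
As $\theta(r)\le C\theta((1+3C_0)r)$, induction with a small $\varepsilon$ gives
$$\Psi(r)\le C\theta(r)\qquad\text{for }r\ge2.\tag{3.3}$$
Finally, $\psi\le C\Psi$ by (2.6). ∎

*Proof of Lemma 3.2.* Write $K=\mathcal C_x^r$, $\mathsf S=\mathsf S_{x,r,\delta}$ and $t=\delta\theta(r)^{-2}$, with $\delta\le1$. By (2.10), $m(K)^2\le\operatorname{cap}(K)\langle m_K,gm_K\rangle$. The Cauchy–Schwarz inequality, (2.12) and (3.2) therefore give
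$$\mathbb M_x[m(K);\,\operatorname{cap}(K)\le t]\le C\big(\sqrt t\,r^{2\beta}\theta(r)\big)^{1/2}=C\delta^{1/4}r^\beta.$$
The rest of $\mathsf S$ contributes at most $\delta r^\beta\theta(r)^{-1}\mathbb M_x[\operatorname{cap}(\mathcal C)>t]\le C\delta^{1/2}r^\beta$.

Now apply (2.7) with $f=1_{\{z\}}$ and $F=1\{z\in K\}1_{\mathsf S}$, and sum over $z$. Until it hits $\partial B(x,r)$, the diffusion connects its position to $x$ inside the ball. Also, $\mathsf S$ is decreasing in $m$. Hence
$$\widehat{\mathbb E}_x[T_x(r);\,\mathsf S]\le\mathbb M_x[m(K);\,\mathsf S]\le C\delta^{1/4}r^\beta.$$
By (2.3), applied to the $j$ largest dyadic scales below $r$, we have $P_x(T_x(r)<c_1(2^{-j}r)^\beta)\le(1-c)^j$ for $r\ge C2^j$. Thus $\widehat{\mathbb P}_x(\mathsf S)\le(1-c)^j+C2^{j\beta}\delta^{1/4}$, and the claim follows. ∎

*Proof of Lemma 3.3.* Constants may depend on $\eta$. Let $B=B(x,r)$, $K=\mathcal C_x^r$, $D_i=B(x,(1+i\eta)r)$ and $A=\partial D_3$. From any point of $\partial D_1\cup\partial D_2$, the diffusion avoids $B$ with probability at least $c$. This follows from (2.2), or on the lattice from the invariance principle and convexity.

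Let $\mathcal F$ be generated by $\varphi1_K$, and suppose by symmetry that $\varphi_x>0$. Let $u\ge0$ be the harmonic extension of $\varphi|_K$, and put
$$M=\sum_pe_K(p)\varphi_p=\mathbb E[\langle e_B,\varphi\rangle\mid\mathcal F].$$
The second equality holds because $e_K$ is the hitting distribution of $K$ from $e_B$. Let $\sigma_p$ be as in (2.4) with $D=D_2$. Applying (2.4) to $D_1$ and to $D_2$ gives
$$\max_{\partial D_2}u\le Cr^{-\nu}M,\qquad\sum_p\sum_{y\in\partial D_2}\varphi_p\sigma_p(y)\le CM.\tag{3.4}$$

Let $\mathcal N$ be the union of $A$ and the negative clusters meeting $A$. It is a.s. disjoint from $K$. Let $\mathcal F'$ be generated by $\mathcal F$ and $\varphi1_{\mathcal N}$. The field is nonnegative on the boundary of $K\cup\mathcal N$. By the formula of Lupu and Werner [LW, (18)],
$$\mathbb P(x\leftrightarrow A\mid\mathcal F')=1-\exp\Big(-2\sum_{p\in\partial K,\,q\in\partial\mathcal N}C^{\rm eff}_{p,q}\,\varphi_p\varphi_q\Big),$$
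where $C^{\rm eff}_{p,q}$ is the mass of excursions from $p$ to $q$ avoiding $K\cup\mathcal N$. Only $q\in A$ contribute, and the corresponding excursions cross $\partial D_2$. Hence
$$\mathbb P(x\leftrightarrow A\mid\mathcal F')\le2\sum_p\sum_{y\in\partial D_2}\varphi_p\sigma_p(y)u'(y),\qquad u'(y)=E_y\big[\varphi^+(X_{H_{\mathcal N}});\,H_{\mathcal N}<H_K\big].$$

Let $y\in\partial D_2$. If $y\in\mathcal N$, then $u'(y)=0$. Otherwise, by facts 2 and 1,
$$u'(y)\le\mathbb E[\varphi_y\mid\mathcal F']\le\mathbb E[m_y;\,y\leftrightarrow K\cup A\mid\mathcal F'].$$
We have $\mathbb E[m_y;\,y\in\mathcal C_x\mid\mathcal F]=u(y)$. Conditioning on $\mathcal C_x$ and using facts 2 and 3, we also have
$$\mathbb E[m_y;\,y\leftrightarrow A,\,y\notin\mathcal C_x\mid\mathcal F]\le\mathbb M_y[y\leftrightarrow A]\le\Psi(\eta r/2).$$
Together with (3.4), this gives
$$\mathbb P(x\leftrightarrow A\mid\mathcal F)\le1\wedge CM\big(\Psi(\eta r/2)+r^{-\nu}M\big)\le C'M\big(\Psi(\eta r/2)+r^{-\nu/2}\big).$$
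It remains to note that $\mathbb M_x[|M|;\,\mathsf E]=\mathbb E[\varphi_x\langle e_B,\varphi\rangle;\,\mathsf E]=\widehat{\mathbb P}_x(\mathsf E)$, by Lemma 2.1. ∎

## 4. The case $3\nu=2\alpha$

Define the weighted escape probability and its mean by
$$\xi_r(x)=\bar e_{\mathcal C_x^r}(x)/m_x,\qquad\bar\xi_r(x)=\widehat{\mathbb E}_x[\xi_r(x)].$$
The function $\xi_r(x)$ is non-increasing in $r$ and in $m$. Under $\widehat{\mathbb P}_x$, the variable $m_x^2/g(x,x)$ is chi-squared with three degrees of freedom, so $\widehat{\mathbb E}_x[\xi_r(x)^2]\le C$. Let $\kappa_z(w)=\mathbb M_z[\bar e_{\mathcal C}(w)]$. By (2.5) and (2.9),
$$\kappa_z(w)\le Cg(z,w),\qquad\kappa_z(w)\le\Gamma g(z,w)\bar\xi_r(w)\ \text{ if }1\le r\le d(z,w)/2C_0.\tag{4.1}$$

For the rest of this section $\nu=2\beta$ and $\alpha=3\beta$. In particular,
$$\sum_zg(y,z)g(z,w)\le C(1+d(y,w))^{-\beta}.\tag{4.2}$$

**Proposition 4.1.** *For $x\in G$ and $2\le s\le r$, one has $\sum_{y\in B(x,r)}\bar\xi_s(y)\le Cr^\alpha(\log s)^{-1/2}$.*

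Some statements below involve a subset $G'\subset G$. Here we only need $G'=G$; another choice is used in Section 5.

*Proof of Proposition 3.1 when $3\nu=2\alpha$.* We may assume $r\ge C$. By (2.1), the left side of (3.1) is at most $C\sum_{w\in B}\kappa_x(w)$. The terms with $d(x,w)\le\sqrt r$ contribute at most $Cr^{\beta/2}$. For the others, $\kappa_x(w)\le Cg(x,w)\bar\xi_{c\sqrt r}(w)$. Applying Proposition 4.1 on dyadic shells gives (3.1).

For (3.2), let
$$W(y,s)=\sum_{w\in B(y,s)}g(y,w)\sum_{z\in G'}g(y,z)\kappa_z(w).$$
We claim that if $0<\varepsilon\le1/2$ and $s=\varepsilon d(x,y)\ge C$, then
$$\sum_{z\in G'}g(y,z)\tau(x,y,z)\le C_1W(y,4s)\max_{B(y,s)}g(x,\cdot)+C(\varepsilon)g(x,y).\tag{4.3}$$
We use the first inequality of (2.13). Its last term contributes $C\sum_zg(y,z)^2g(x,z)\le Cg(x,y)$. In its main term, write
$$(g-g_{\mathcal C})(x,y)=E_y[g(X_{H_{\mathcal C}},x);\,H_{\mathcal C}<\infty].$$

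Consider first the part where $z\in B(y,2s)$ and $X_{H_{\mathcal C}}\in B(y,s)$. By (2.1), it contributes at most
$$C_1\max_{B(y,s)}g(x,\cdot)\sum_{z\in G'\cap B(y,2s)}\sum_wg(y,z)g(y,w)\kappa_z(w).$$
The terms with $d(y,w)>4s$ add at most $Cs^\beta\sum_{d(y,w)>4s}g(y,w)^2\le C$ to the double sum.

For the remaining part, use a union bound over an endpoint $w\in\mathcal C$ of the edge containing $X_{H_{\mathcal C}}$. By (2.5), this gives $C\sum g(y,z)g(z,w)g(y,w)g(w,x)$, summed over pairs with $d(y,w)\ge s/2$ or $d(y,z)>2s$. For each $w$, the sum over $z$ of the first two factors is at most $Cs^{-\beta}$. By (4.2), the total is at most $Cs^{-\beta}d(x,y)^{-\beta}\le C(\varepsilon)g(x,y)$. This proves (4.3).

To bound $W$, let $2^k\le d(y,w)<2^{k+1}$ with $k\ge C$. Split the sum over $z$ at $d(z,w)=2^{k/2}$. By (4.1) and (4.2),
$$\sum_zg(y,z)\kappa_z(w)\le C2^{-3k\beta/2}+C2^{-k\beta}\bar\xi_{c2^{k/2}}(w).$$
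By Proposition 4.1, this shell contributes at most $Ck^{-1/2}$ to $W$. So $W(y,s)\le C\sqrt{\log s}$, and (4.3) gives
$$\sum_zg(y,z)\tau(x,y,z)\le Cg(x,y)\sqrt{\log(2+d(x,y))}.\tag{4.4}$$
For $d(x,y)\le C$, this follows directly from (2.13). Summing over $y\in B$ proves (3.2). ∎

Proposition 4.1 rests on two lemmas about the potential of the cluster at its root,
$$U_r(x)=\sum_{z\in G'\cap\mathcal C_x^r}g(x,z)m_z.$$

**Lemma 4.2.** *Let $B$ be a ball, and let $S\subset G$ be such that $B(x,s)\subset B\subset B(x,r)$ for all $x\in S$. Then*
$$\sum_{x\in S}\widehat{\mathbb E}_x[\xi_r(x)U_s(x)]\le|B\cap G'|.$$

*Proof.* For vertices $x,z\in B$, let $F_{x,z}=\bar e_{\mathcal C_x^B}(x)\,g(x,z)\,m_z1\{z\in\mathcal C_x^B\}$. It vanishes unless $\mathcal C_x^B=\mathcal C_z^B$. So (2.8) gives $\widehat{\mathbb E}_x[F_{x,z}/m_x]=\widehat{\mathbb E}_z[F_{x,z}/m_z]$. An equilibrium potential equals $1$ on its set, whence $\sum_xF_{x,z}/m_z=1$. On the other hand, $\sum_{z\in G'}F_{x,z}/m_x\ge\xi_r(x)U_s(x)$ for $x\in S$. Sum over $x\in B$ and $z\in B\cap G'$. ∎

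Fix $\Lambda\ge2$ and $r_0\ge C$. Given $x\in G$, put $r_j=r_0\Lambda^j$, $B_j=B(x,r_j)$, $A_j=B_j\setminus(B_{j-1}\cup\partial B_j)$ and $f=g(x,\cdot)1_{G'}$. For $j\ge1$ let
$$a_j=\sum_{y\in A_j}\ \min_{x'\in\partial B_{j-1}}g_{\partial B_j}(x',y)\ \widehat{\mathbb E}_y\big[\xi_{2r_j}(y)\,\langle f,\ell(H_{A_j^c})\rangle\big].\tag{4.5}$$

**Lemma 4.3.** *For $0<\varepsilon<1$, $r\ge r_0$ and $n=\log r$,*
$$\widehat{\mathbb P}_x\Big(U_r(x)\le(1-\varepsilon)\sum_{j\ge1:\,r_j\le r}a_j-n^{1/5}\Big)\le C(\Lambda)\,e^{-\varepsilon n^{1/10}}.$$

*Proof.* We start with an elementary bound. Suppose that $Y_j\ge0$, $j\le Cn$, are adapted, with conditional means $\mu_j\ge a_j$ and conditional second moments at most $2n^{1/10}\mu_j+C/n$. For $s=\varepsilon n^{-1/10}$, the conditional mean of $e^{-sY_j}$ is at most $\exp(-s(1-\varepsilon)a_j+C/n)$. Markov's inequality then gives
$$\mathbb P\Big(\sum Y_j\le(1-\varepsilon)\sum a_j-n^{1/5}\Big)\le Ce^{-\varepsilon n^{1/10}}.\tag{4.6}$$

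Constants may now depend on $\Lambda$. Couple independent fields $\varphi^{A_j}$ with $\varphi$ as in fact 3. Let $\omega_j$ be the part of $X$ between $H_{\partial B_{j-1}}$ and $H_{\partial B_j}$. For a cluster $K$ of $\varphi^{A_j}$, put $Y(K)=\langle f,|\varphi^{A_j}|1_K\rangle$. Let $Y_j$ be the sum of $Y(K)$ over the clusters whose interior is visited by $\omega_j$. Then $\sum_jY_j\le U_r(x)$. It suffices to check the two moment conditions when $\omega_j$ starts from a given $x'\in\partial B_{j-1}$.

By the last-exit decomposition, $\omega_j$ visits $K$ with probability at least $\sum_yg_{\partial B_j}(x',y)\bar e_K(y)$. Writing $\mathbb M^{A_j}$ for the weighted measure of $\varphi^{A_j}$, we get
$$\mathbb E[Y_j]\ge\sum_{y\in A_j}g_{\partial B_j}(x',y)\,\mathbb M_y^{A_j}\big[\langle f,m_{\mathcal C}\rangle\,\bar e_{\mathcal C}(y)/m_y\big].$$
Apply (2.7) in $A_j$. Since $A_j\subset B(y,2r_j)$, monotonicity bounds the integrand below by $\xi_{2r_j}(y)$. Hence $\mathbb E[Y_j]\ge a_j$.

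Given one cluster, facts 2 and 3 show that the others contribute at most $\mathbb E[Y_j\mid\omega_j]$ on average. Therefore
$$\mathbb E[Y_j^2]\le\mathbb E[Y_jZ],\qquad Z=\Big(\sum_KY(K)^2\Big)^{1/2}+\mathbb E[Y_j\mid\omega_j].$$
We claim that every moment of $Z$ is bounded. By fact 1, $\sum_KY(K)^2$ is a conditional expectation of $\langle f,\varphi^{A_j}\rangle^2$, and the Gaussian variable $\langle f,\varphi^{A_j}\rangle$ has variance at most $Cr_j^{\alpha+\beta-2\nu}=C$. Next, a cluster contributing to $Y_j$ contains a vertex of $\omega_j$ or a neighbor of one. So (2.5) gives $\mathbb E[Y_j\mid\omega_j]\le Cr_j^{-\beta}|\omega_j\cap G|$, which has bounded moments by Kac's argument. This proves the claim.

With $b=n^{1/10}$, we have $Y_jZ\le bY_j+\frac12Y_j^2+\frac12Z^21\{Z>b\}$. It follows that $\mathbb E[Y_j^2]\le2b\,\mathbb E[Y_j]+C/n$, and (4.6) applies. ∎

*Proof of Proposition 4.1.* Fix $x_0$ and a large $r$, and let $n=\log r$. Put $q=\bar\xi_{4r}1_{B(x_0,r)}$ and $S=\sum_xq(x)$. By a covering argument, it suffices to show that $S\le Cr^\alpha n^{-1/2}$. Below, $k$ ranges over the integers in $[k_0,\log_2r-k_0]$, for a large constant $k_0$.

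Take $G'=G$ and $\Lambda=C_0^4$. Suppose that $C_0r_{j-1}\le d(x,y)\le r_j/C_0$. By (2.2), the minimum in (4.5) is at least $c\,d(x,y)^{-\nu}$. Also $B(y,d(x,y)/2)\subset A_j$, so
$$\langle f,\ell(H_{A_j^c})\rangle\ge c\,d(x,y)^{-\nu}\,T_y(d(x,y)/2).$$
For two values of $r_0$ with ratio $C_0^2$, these ranges of $d(x,y)$ together cover $[C,r/C]$. For one of the two values we thus have $\sum_ja_j\ge c\,\mathcal W(x)$, where
$$\mathcal W(x)=\sum_k2^{-k\alpha}\sum_{y:\,2^{k+1}\le d(x,y)<2^{k+2}}\widehat{\mathbb E}_y\big[\xi_{4r}(y);\,T_y(2^k)\ge c_12^{k\beta}\big]\le Cn.$$
Since $\xi_{4r}(x)$ is bounded in $L^2$, the exceptional event of Lemma 4.3 contributes $o(1/n)$ to its mean. Lemma 4.2 with $B=B(x_0,2r)$ therefore gives
$$\sum_xq(x)\mathcal W(x)\le Cr^\alpha+Cn^{1/5}S.$$

Let $w_k(y)=2^{-k\alpha}\sum_{x:\,2^{k+1}\le d(x,y)<2^{k+2}}q(x)$, which is at most $C$. The left side of the last display is at least
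$$\sum_{y\in B(x_0,r)}\widehat{\mathbb E}_y\Big[\xi_{4r}(y)\sum_kw_k(y)1\{T_y(2^k)\ge c_12^{k\beta}\}\Big].$$
By (2.3) and (4.6), the inner sum exceeds $c\sum_kw_k(y)-n^{1/5}$ outside an event of probability $Ce^{-cn^{1/10}}$. Hence $\sum_yq(y)\sum_kw_k(y)\le Cr^\alpha+Cn^{1/5}S$. Summing a geometric series, we can replace shells by balls:
$$\sum_k2^{-k\alpha}\sum_{x,y:\,d(x,y)\le2^k}q(x)q(y)\le Cr^\alpha+Cn^{1/5}S.$$

For each $k$, partition the vertices of $B(x_0,r)$ into at most $C(r2^{-k})^\alpha$ sets of diameter at most $2^k$. By the Cauchy–Schwarz inequality, the $k$-th term on the left is at least $cr^{-\alpha}S^2$. Thus $nr^{-\alpha}S^2\le Cr^\alpha+Cn^{1/5}S$, which gives $S\le Cr^\alpha n^{-1/2}$. ∎

## 5. Proof of Theorem 1.2

Now $\mathcal G=\mathbb Z^\alpha$ with $\alpha\ge6$, and $\mathcal C=\mathcal C_0$. Let $\mathcal H$ be the set of smooth $h:\mathbb R^\alpha\to(0,\infty)$ that equal a multiple of $|x|^{2-\alpha}$ outside a compact set. Constants may depend on $h$ and on the norm.

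Write $h_R(x)=h(x/R)$ for $x\in\mathbb Z^\alpha$, extended affinely along edges. By Taylor's formula,
$$|Lh_R(x)+R^{-2}\Delta h(x/R)|\le CR^{-4}(1+|x|/R)^{-\alpha-2}.\tag{5.1}$$
So $Lh_R$ is summable, and $h_R=g(Lh_R)$ by the maximum principle. Put
$$Q=Q_{h_R}(\mathcal C),\qquad\mu=\langle h_R^2,m_{\mathcal C}\rangle,\qquad\Sigma=\mathbb M_0[\mu].$$
By (2.5), $\Sigma$ is of order $R^2$. The main step is the following law of large numbers.

**Proposition 5.1.** *With $\gamma_R$ as in Theorem 1.2, one has $\mathbb M_0\big[|Q-\gamma_R\mu|\big]=o(\gamma_RR^2)$ for every $h\in\mathcal H$.*

*Proof of Theorem 1.2.* Let $a=2/(\gamma_RR^2)$, which is of order $\theta(R)$, and let $c_g=\sqrt{2/(\pi g(0,0))}$. We must show that $2\psi(R)\sim c_g\,v(0)\,a$.

For $h\in\mathcal H$, put $Y=-a\langle Lh_R,m_{\mathcal C}\rangle-a^2Q/2$. By (2.11) and symmetry,
$$\mathbb E[1-e^Y]=\mathbb P(|\varphi_0|\le ah(0))\sim c_g\,h(0)\,a.\tag{5.2}$$
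Let $f=h^2-\Delta h$, and define the remainder $\mathcal R$ by
$$Y=-aR^{-2}\langle f_R,m_{\mathcal C}\rangle+\mathcal R.$$
By (5.1) and Proposition 5.1, $\mathbb M_0[|\mathcal R|]=o(a)$. Both $|Y|$ and $|\mathcal R|$ are bounded by the increasing variable
$$Z=CaR^{-2}\big\langle(1+|\cdot|/R)^{-3},m_{\mathcal C}\big\rangle+a^2Q,$$
and $\mathbb M_0[Z]\le Ca$. Hence (2.6) gives $\mathbb E[Z]\le Ca$ and $\mathbb E|\mathcal R|=o(a)$.

*Lower bound.* Choose $h\in\mathcal H$ equal to $(1+\varepsilon)^{-2}v(\cdot/(1+\varepsilon))$ near $\overline{\mathsf D}$. Then $f=0$ on $\overline{\mathsf D}$. If $\mathcal C$ does not reach $\partial B(0,R)$, then $Y=\mathcal R$, and so $1-e^Y\le|\mathcal R|$. By (5.2), $2\psi(R)\ge(c_gh(0)+o(1))a$. Let $\varepsilon\to0$.

*Upper bound.* Let $0<\varepsilon<1$ and $\Lambda>v(0)$. Take a smooth, concave, non-decreasing $\Phi$ that is the identity on $[0,\Lambda]$ and is constant on $[(1+\varepsilon)\Lambda,\infty)$. Put $h=(1+\varepsilon)^2\Phi(v)$ in $\mathsf D$. There,
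$$\Delta h\le(1+\varepsilon)^2\Phi'(v)v^2\le h^2.$$
The function $h$ is constant near $\partial\mathsf D$. Continue it by the Newtonian potential of a smooth nonnegative radial density, supported in a shell surrounding $2\mathsf D$ and normalized to match this constant. Then $h\in\mathcal H$ and $h(0)=(1+\varepsilon)^2v(0)$. Moreover, $f\ge0$ everywhere and $f\ge\Lambda^2$ on $2\mathsf D\setminus\mathsf D$.

Since $h>0$ and $Z$ is increasing, (2.11) gives $\mathbb E[e^Y;\,Z>t]\le\mathbb P(Z>t)\le Ca/t$. Since $Y\le|\mathcal R|$, it follows that $\mathbb E[(e^Y-1)^+]\le Ca/t+e^t\,\mathbb E|\mathcal R|$ for every $t>0$. This expectation is therefore $o(a)$. As $y\mapsto(1-e^y)^+$ is Lipschitz, (5.2) now gives
$$\mathbb E\big[1-\exp(-aR^{-2}\langle f_R,m_{\mathcal C}\rangle)\big]\le(c_gh(0)+o(1))\,a.$$
Apply Markov's inequality, then let $\Lambda\to\infty$ and $\varepsilon\to0$. For every $\delta>0$ we obtain
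$$\limsup_{R\to\infty}a^{-1}\,\mathbb P\big(m(\mathcal C\cap R(2\mathsf D\setminus\mathsf D))\ge\delta R^2/a\big)\le c_g\,v(0).\tag{5.3}$$

It remains to rule out long clusters of small mass. Let $0<\varepsilon<1$, $K=\mathcal C_0^{(1+\varepsilon)R}$ and $\mathsf E=\{m(K\setminus R\mathsf D)<\delta R^2/a\}$. Under $\widehat{\mathbb P}_0$, let $y$ be the point where $X$ hits $\partial B(0,(1+\varepsilon/2)R)$. Then $K\setminus R\mathsf D$ contains $\mathcal C_y^{\varepsilon R/4}$. By the Markov property, monotonicity and Lemma 3.2, $\widehat{\mathbb P}_0(\mathsf E)\to0$ as $R\to\infty$ and then $\delta\to0$.

Let $R'=(1+\varepsilon)(1+3\varepsilon)R$. Lemma 3.3 with $\eta=\varepsilon$, together with (3.3) and (2.6), shows that $a^{-1}\mathbb P(\mathsf E,\,0\leftrightarrow\partial B(0,R'))\to0$ in the same limit. The complement of $\mathsf E$ is covered by (5.3). Hence $\limsup2\psi(R')/a\le c_gv(0)$, and we let $\varepsilon\to0$. ∎

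We turn to Proposition 5.1. Let $\mathcal I=\langle h_Rm_{\mathcal C},\,g(h_Rm_{\mathcal C})\rangle$. By (2.10) and the inequality $2h_R(y)h_R(z)\le h_R(y)^2+h_R(z)^2$,
$$\mu^2\le Q\,\mathcal I,\qquad\mathbb M_0[\mathcal I]\le\sum_{y,z\in\mathbb Z^\alpha}h_R(y)^2g(y,z)\tau(0,y,z).\tag{5.4}$$

To avoid losing the factor $C_1$ in (2.1), we divide each edge into $N$ edges of weight $N$, with $N$ large. This changes neither the metric graph nor the field, and $Q,\mu,\mathcal I,\Sigma$ keep their meaning. The new graph has vertex set $G_N$ and satisfies our assumptions with the Euclidean metric. From now on, balls and the quantities $\bar e$, $\xi$, $\kappa$ refer to this graph, and $G'=\mathbb Z^\alpha$.

Constants $C_N$ and error terms $o(\cdot)$ may depend on $N$, while $C$ does not. For neighbors $p,p'$ we have $P_{p'}(H_p=\infty)\le1/(Ng(p,p))\le C/N$, and so $C_1\le1+C/N$. The function $\bar\xi_r$ is $\mathbb Z^\alpha$-periodic. Put
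$$\bar\xi(r)=\sum_{p\in G_N\cap[0,1)^\alpha}\bar\xi_r(p),\qquad Q^r=\sum_{p\in\mathcal C\cap G_N}h_R(p)^2\,\bar e_{\mathcal C_p^r}(p).$$

**Lemma 5.2.** *For $r\ge1$ and $R\ge C_N$,*
$$Q\le(1+C/N)\,Q^r+C_N(r/R)^2\sum_{p\in\mathcal C\cap G_N}h_R(p)^2.$$

*Proof.* Let $S=\mathcal C\cap G_N$ and $k=k_NR^{-2}$, with a large constant $k_N$. Kill $X$ at rate $k$ per unit of local time on $G_N$, and let $\chi(p)$ be the probability that it hits $S$ from $p$. Let $L_N$ and $\mathcal E$ be the Laplacian and the Dirichlet form of the new graph. Then $\rho=(L_N+k)\chi$ vanishes off $S$, and
$$\rho(p)=k+N\sum_{p'\sim p}(1-\chi(p'))\qquad\text{for }p\in S.$$
From a neighbor $p'$ of $p$, the expected local time on $G_N$ before the last visit to $B(p,r)$ is $\sum_wg(p',w)P_w(H_{B(p,r)}<\infty)\le C_Nr^2$. Hence
$$1-\chi(p')\le P_{p'}\big(H_{\mathcal C_p^r\cap G_N}=\infty\big)+C_Nkr^2.$$
This gives $\rho(p)\le\bar e_{\mathcal C_p^r}(p)+C_Nkr^2$. Taking $r=1$, it also gives $\chi\ge(1+C'/N)^{-1}$ on the neighbors of $S$.

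It follows that $\phi=h_R\wedge(1+C'/N)h_R\chi$, extended affinely from $G_N$, equals $h_R$ on $\mathcal C$. Neighbors satisfy $|h_R(p)-h_R(p')|\le CR^{-1}h_R(p)$, and $\phi=(1+C'/N)h_R\chi$ wherever $\chi<1/2$. Therefore
$$Q\le\mathcal E(\phi)\le(1+C'/N)^2\,\mathcal E(h_R\chi)+C_NR^{-2}\sum_ph_R(p)^2\chi(p)^2.$$
Summation by parts gives
$$\mathcal E(h_R\chi)=\sum_ph_R^2\chi L_N\chi+\sum_{\{p,p'\}}N\chi(p)\chi(p')\big(h_R(p)-h_R(p')\big)^2\le\sum_Sh_R^2\rho-(k-C_NR^{-2})\sum_ph_R^2\chi^2.$$
The constants $C_N$ in the last two displays do not depend on $k_N$. For large $k_N$ we thus get $Q\le(1+C/N)\sum_Sh_R^2\rho$. ∎

*Proof of Proposition 5.1 for $\alpha=6$.* By [La, Theorem 1.5.4] and the identity $-\Delta|x|^{-2}=4|x|^{-4}$,
$$g(x,y)\sim\frac1{4\pi^3|x-y|^4},\qquad\sum_{z\in\mathbb Z^6}g(x,z)g(z,y)\sim\frac1{16\pi^3|x-y|^2}.\tag{5.5}$$
The unit sphere has area $\pi^3$. So the product of these two functions has radial density $c_*\,\mathrm d\rho/\rho$, where $c_*=1/(64\pi^3)$. Note that $\gamma_R=(2c_*\log R)^{-1/2}$.

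Let $J(r)=\int_1^r\bar\xi(s)\,\mathrm ds/s$. By Proposition 4.1,
$$\bar\xi(r)\le C_N(\log r)^{-1/2},\qquad J(r)\le C_N\sqrt{\log r}.\tag{5.6}$$

*Step 1: the means of $Q$ and $\mathcal I$.* Apply Lemma 5.2 with $r=R/\log R$. Use (2.9) for $|p|\ge\sqrt{rR}$ and (2.5) for the other terms. This gives
$$\mathbb M_0[Q]\le\big((1+C/N)\,\bar\xi(R/\log R)+o((\log R)^{-1/2})\big)\Sigma.\tag{5.7}$$

Next consider a term of $W(y,s)$ with $\rho=|w-y|$ large. Split the sum over $z$ at $|z-w|=\rho/\log\rho$. By (4.1) and (5.5),
$$\sum_{z\in\mathbb Z^6}g(y,z)\kappa_z(w)\le\frac{1+o(1)}{16\pi^3\rho^2}\,\bar\xi_{\rho/\log^2\rho}(w)+\frac{C_N}{\rho^2\log^2\rho}.$$
Sum against $g(y,w)$ and change variables from $\rho$ to $\rho/\log^2\rho$. With (5.6), we obtain $W(y,s)\le c_*J(s)+o(\sqrt{\log s})$.

Insert this into (4.3), where $\varepsilon$ is arbitrary, and then into (5.4), using (4.4) for bounded $y$. Since $J(|y|)\le J(R)+C_N\log^+(|y|/R)$, we get
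$$\mathbb M_0[\mathcal I]\le\big((1+C/N)\,c_*J(R)+o(\sqrt{\log R})\big)\Sigma.\tag{5.8}$$
By (5.4), $\Sigma^2\le\mathbb M_0[Q]\,\mathbb M_0[\mathcal I]$. By (5.6), $J(R)-J(R/\log R)\to0$. Hence
$$\liminf_{r\to\infty}c_*\bar\xi(r)J(r)\ge1-C/N.\tag{5.9}$$

*Step 2: the reverse inequality.* We show that
$$\limsup_{r\to\infty}c_*\bar\xi(r)J(r)\le1.\tag{5.10}$$
Fix a small $\varepsilon>0$, then a large $b$, and take $\Lambda=b^{1/\varepsilon}$ in (4.5). We keep only those $y$ for which $\rho=|x-y|$ lies in $[b^2r_{j-1},r_j/b]$. For these, the minimum in (4.5) is at least $(1-\varepsilon)g(x,y)$.

Start $X$ from $y$ and let $\sigma=H_{\partial B(y,br_{j-1})}$. With $f=g(x,\cdot)1_{\mathbb Z^6}$ as in (4.5), put $f'=f1\{|\cdot-x|\ge\rho/b\}$ and
$$Z=\langle f',\ell(H_{\partial B_j})-\ell(\sigma)\rangle,\qquad Z'=(Z\wedge b\rho^{-2})\,1\{X\text{ avoids }B_{j-1}\cup B(y,r_{j-1})\text{ after }\sigma\}.$$
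Then $Z'\le\langle f,\ell(H_{A_j^c})\rangle$. Condition on the path up to time $\sigma$. By (5.5), the mean of $Z$ is asymptotic to $1/(16\pi^3\rho^2)$ as $b\to\infty$. Its second moment is at most $2g(f'\,gf')(X_\sigma)\le C\rho^{-4}\log b$. The avoidance event fails with probability at most $Cb^{-4}$. So for large $b$, the conditional mean of $Z'$ is at least $(1-\varepsilon)/(16\pi^3\rho^2)$.

On the avoidance event, $\xi_{r_{j-1}}(y)$ equals its value computed from $m^\sigma$. That value is independent of the future given the path up to $\sigma$, and its mean is at least $\bar\xi_{r_{j-1}}(y)$. Since $\xi_{2r_j}\le\xi_{r_{j-1}}$ and $Z'\le b\rho^{-2}$, we obtain
$$\widehat{\mathbb E}_y[\xi_{2r_j}(y)Z']\ge\frac{1-\varepsilon}{16\pi^3\rho^2}\,\bar\xi_{r_{j-1}}(y)-\frac b{\rho^2}\big(\bar\xi_{r_{j-1}}(y)-\bar\xi_{2r_j}(y)\big).$$
Summing over $y$ gives
$$a_j\ge(1-C\varepsilon)\,c_*\bar\xi(r_{j-1})\log\Lambda-C_N(\varepsilon)\big(\bar\xi(r_{j-1})-\bar\xi(r_{j+1})\big).$$
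The last terms telescope and $\bar\xi$ is non-increasing. Hence $\sum_{r_j\le\varepsilon r}a_j\ge(1-C\varepsilon)c_*J(r)-C_N(\varepsilon)$.

Apply Lemma 4.2 with $B=B(0,r/2)$, $s=\varepsilon r$, and $S$ the vertex set of $B(0,(1/2-\varepsilon)r)$. Combined with Lemma 4.3, it gives
$$\bar\xi(r)\big((1-C\varepsilon)c_*J(r)-2(\log r)^{1/5}\big)\le1+C\varepsilon+o(1).$$
In view of (5.6), this proves (5.10).

*Step 3: conclusion.* The derivative of $J(r)^2$ with respect to $\log r$ is $2\bar\xi(r)J(r)$. By (5.9) and (5.10), both $\gamma_rc_*J(r)$ and $\bar\xi(r)/\gamma_r$ are therefore within $C/N$ of $1$ for large $r$. Insert this into (5.7) and (5.8). Since $Q$ and $\mathcal I$ do not depend on $N$, we may let $N\to\infty$, and we get
$$\mathbb M_0[Q]\le(1+o(1))\,\gamma_R\Sigma,\qquad\mathbb M_0[\mathcal I]\le(1+o(1))\,\Sigma/\gamma_R.$$
By (5.4),
$$(Q-\gamma_R\mu)^2/Q\le Q-2\gamma_R\mu+\gamma_R^2\,\mathcal I,$$
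and the right side has $\mathbb M_0$-integral $o(\gamma_R\Sigma)$. The Cauchy–Schwarz inequality concludes the proof. ∎

*Proof of Proposition 5.1 for $\alpha>6$.* Here $\alpha-3\nu/2\le-1/2$. So (2.13) gives, for $p\in G_N$ and $s\ge1$,
$$\sum_{p'\in G_N:\,|p'-p|\ge s-1}g(p,p')\tau(0,p,p')\le C_N\,g(0,p)\,\big(s\wedge(1+|p|)\big)^{-1/2}.\tag{5.11}$$

*Step 1: localization.* Let $Q^\infty=\sum_ph_R(p)^2\bar e_{\mathcal C}(p)$, which is at most $Q^r$. The measure $\rho=h_R\bar e_{\mathcal C}$ satisfies $\langle\rho,g\rho\rangle\le Q^\infty=\langle h_R,\rho\rangle$, with sums over $G_N$. So (2.10) gives $Q^\infty\le Q$. We claim that
$$\lim_{r\to\infty}\limsup_{R\to\infty}R^{-2}\,\mathbb M_0[Q^r-Q^\infty]=0.\tag{5.12}$$
For $p\in\mathcal C\cap G_N$, a union bound gives
$$\bar e_{\mathcal C_p^r}(p)-\bar e_{\mathcal C}(p)\le C_N\sum_{p'\in\mathcal C\setminus\mathcal C_p^r}g(p,p').$$
By the FKG inequality, $\mathbb M_0[p,p'\in\mathcal C]\le C\tau(0,p,p')$. By (5.11), the pairs with $|p'-p|\ge s$ therefore contribute at most $C_Ns^{-1/2}$ to the limit superior.

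For any other pair, the event $p'\in\mathcal C_p\setminus\mathcal C_p^r$ implies, when $r>s$, the event $\mathsf E_r$ that $p'$ is connected inside $B(p,r)$ to $\partial B(p,r)$ but not to $p$. Under $\widehat{\mathbb P}_p$ the only unbounded cluster is that of $p$. Hence $\widehat{\mathbb E}_p[1/m_p;\,\mathsf E_r]\to0$ as $r\to\infty$, by dominated convergence. Applying (2.9) and letting $s\to\infty$ proves (5.12).

*Step 2: averaging.* We show that, for fixed $r$,
$$\mathbb M_0\big[|Q^r-\bar\xi(r)\mu|\big]=o(R^2).\tag{5.13}$$
For $y\in\mathbb Z^\alpha$ and a cluster $K$, let
$$\zeta_y(K)=\sum_{p\in K\cap G_N\cap(y+[0,1)^\alpha)}\bar e_{\mathcal C_p^r}(p)-\bar\xi(r)\,m_K(y),\qquad F_y=\sum_K\operatorname{sgn}(\varphi|_K)\,\zeta_y(K).$$
Then $F_y$ is an odd, square-integrable function of the field in $B_y=B(y,r+1)$. By Lemma 2.1, $\mathbb E[F_y\langle e_{B_y},\varphi\rangle]=0$.

Let $y\to\infty$. By the Markov property, we may replace each factor in $\mathbb E[F_0F_y]$ by its conditional expectation given the field on the boundary of its ball. Let $\eta$ be the vector $\varphi|_{\partial B_0}$ multiplied by its inverse covariance matrix, and define $\eta'$ likewise for $B_y$. The joint density of the two boundary vectors, relative to the product of their laws, is
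$$1+\sum_{w\in\partial B_0,\,w'\in\partial B_y}g(w,w')\eta_w\eta'_{w'}+O(g(0,y)^2)\quad\text{in }L^2.$$
Since $g(w,w')\sim g(0,y)$ and $\sum_w\eta_w=\langle e_{B_0},\varphi\rangle$, we get $\mathbb E[F_0F_y]=o(g(0,y))$.

For continuous, compactly supported $f$, put $Z_f(K)=\sum_yf(y/R)\zeta_y(K)$. By fact 1,
$$\mathbb E\Big[\sum_KZ_f(K)^2\Big]=\sum_{y,y'}f(y/R)f(y'/R)\,\mathbb E[F_yF_{y'}]=o(R^{\alpha+2}).$$
Let $S=\mathbb Z^\alpha\cap B(0,\varepsilon R)$. By the Cauchy–Schwarz inequality and (2.5),
$$\sum_{x\in S}\mathbb M_x\big[|Z_f(\mathcal C_x)|\big]=\mathbb E\Big[\sum_Km(K\cap S)\,|Z_f(K)|\Big]=o(R^{\alpha+2}).$$
So some $x\in S$ satisfies $\mathbb M_0[|Z_{f(\cdot+x/R)}(\mathcal C)|]=o(R^2)$, by translation invariance.

By (2.5), $\mathbb M_0[|\zeta_y(\mathcal C)|]\le C_Ng(0,y)$. Letting $\varepsilon\to0$ and using the uniform continuity of $f$, we get $\mathbb M_0[|Z_f(\mathcal C)|]=o(R^2)$. The same bound on $\zeta_y$ extends this to $f=h^2$ by truncation. As $Q^r-\bar\xi(r)\mu=Z_{h^2}(\mathcal C)+O(Q^r/R)$, (5.13) follows.

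*Step 3: conclusion.* Let $\gamma^{(N)}=\lim_{r\to\infty}\bar\xi(r)$, which does not depend on $h$. Lemma 5.2, the bound $Q^\infty\le Q$, (5.12) and (5.13) give
$$\limsup_{R\to\infty}\Sigma^{-1}\,\mathbb M_0\big[|Q-\gamma^{(N)}\mu|\big]\le C\gamma^{(N)}/N.$$
Comparing two values of $N$ shows that $\gamma^{(N)}$ converges to a finite limit $\gamma$, and then $\mathbb M_0[|Q-\gamma\mu|]=o(R^2)$. Finally, (5.4) and (5.11) give $\mathbb M_0[\mathcal I]\le C\Sigma$. Hence $\mathbb M_0[Q]\ge\Sigma^2/\mathbb M_0[\mathcal I]\ge c\Sigma$, and $\gamma>0$. ∎
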